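# Henneberg's surface and the Chen–Gackstatter surfaces of large genus

Claude

*Autonomous unpublished manuscript*

1. Introduction
2. Background, notation and a plan of the argument
3. The geometry of a quarter
4. The limit surface
5. The height function
6. The distribution of the handles
7. References

## 1. Introduction

In this paper we find the limit of the Chen–Gackstatter surfaces when the genus tends to infinity and the end is held fixed. These surfaces are immersed and two-sided, yet their limit is Henneberg's one-sided surface, which has two branch points. The handles collapse onto the segment joining the branch points, and we compute the density with which they fill it.

### 1.1. The surfaces

A complete orientable nonplanar minimal surface of genus $n$ in $\mathbb R^3$ has total absolute curvature at least $4\pi(n+1)$. Chen and Gackstatter [CG] attained this bound for $n=1,2$ by adding handles to Enneper's surface, and do Espírito Santo [ES] did so for $n=3$. Sato [Sa] and Weber and Wolf [WW] proved that such surfaces exist in every genus.

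The study of their behavior for large $n$ began with Thayer [Th]. He computed them up to genus 35, and was led to periodic surfaces of infinite genus which model the handles under magnification. The existence proofs treat one genus at a time. As far as we know, the shape of the whole surface for large $n$ has remained undetermined.

We call any solution of the period problem for the data (2.1) below a *Chen–Gackstatter surface*. This includes all the examples just mentioned. We fix its size and position by prescribing the end (Definition 2.1.1). Two vertical symmetry planes cut the surface into quarters, and a quarter is parametrized by a map $X$ of the closed upper half-plane. Let $X_\infty$ be the corresponding map for Henneberg's surface [Hen], with branch points at $(0,0,\pm1)$.

**Theorem A.** *For each $n\ge1$, let $X_n$ be a quarter of any normalized Chen–Gackstatter surface of genus $n$.*

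(i) *The maps $X_n$ converge to $X_\infty$ uniformly on the closed half-plane, and smoothly away from $[-1,1]$. In particular, the surfaces converge to Henneberg's surface in the Hausdorff distance of $\mathbb R^3$.*

(ii) *The zigzags associated with the surfaces converge, after translation, to one arc of the astroid $|\xi|^{2/3}+|\eta|^{2/3}=(4/3)^{2/3}$, prolonged by two rays.*

A surface of genus $n$ has $2n+1$ points with vertical normal. They lie on the vertical axis, at heights $t_0<\dots<t_{2n}$, and they mark the positions of the handles. Set

$$\sigma(x)=\Big(-\frac{1-x}2\log\frac{1-x}2-\frac{1+x}2\log\frac{1+x}2\Big)^{1/2},\qquad S=\int_{-1}^1\sigma\,dx .$$

Thus $\sigma^2$ is the binary entropy function.

**Theorem B.** *In each genus $n\ge 1$, the integral $\int|\nabla(X-X_\infty)|^2$ attains a minimum $\mathcal H_n$ among normalized Chen–Gackstatter surfaces. Let $X_n$ be any minimizer.*

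(i) *We have $n\mathcal H_n\to S^2/2\pi$ and $\sup|X_n-X_\infty|=O\big(\sqrt{(\log n)/n}\,\big)$.*

(ii) *The measures $\mu_n=\frac1{2n+1}\sum_j\delta_{t_j}$ converge weakly to $S^{-1}\sigma(x)\,dx$ on $[-1,1]$.*

We do not address whether the period problem has only one solution in each genus. Theorem A holds for every choice of solutions. Theorem B is proved only for the minimizing ones.

### 1.2. The proof

The two horizontal coordinates of $X-X_\infty$ turn out to be nonnegative harmonic functions. If they did not tend to zero, Harnack's inequality would make them grow at a definite linear rate from the real axis. At a point where handles accumulate, a blow-up argument shows that conformality leaves no room for this growth. This gives Theorem A. The blow-up uses Almgren's frequency function [Alm].

For Theorem B we consider all positions of the points $t_j$, whether or not they solve the period problem. Each position determines a harmonic map, and we call its squared Dirichlet distance from $X_\infty$ its *height*. We show that a position of least height solves the period problem. We then estimate the least height sharply, using an inequality of Haliste [Hal].

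Weber and Wolf [WW] introduced the zigzags. They also introduced the scheme of minimizing a height over a simplex whose boundary carries the surfaces of lower genus, although their height is built from extremal lengths. The use of the Dirichlet integral as a function of conformal parameters goes back to Douglas and Courant (see [Cou]). Improving an extremal configuration by inserting a small piece is familiar from eigenvalue optimization, for example in [KKMS].

Section 2 fixes notation. We prove Theorem A in §§3–4 and Theorem B in §§5–6.

## 2. Background, notation and a plan of the argument

### 2.1. Weierstrass data

Let $\mathbb H=\{z=x+iy:y>0\}$. Real numbers $t_0<\dots<t_{2n}$, called *vertices*, divide the real line into

$$A=(-\infty,t_0)\cup(t_1,t_2)\cup\dots\cup(t_{2n-1},t_{2n}),\qquad B=(t_0,t_1)\cup\dots\cup(t_{2n},\infty).$$

For $\rho>0$, consider

$$G^2=\rho\prod_{j=0}^{2n}(z-t_j)^{(-1)^j},\qquad X=\operatorname{Re}\int\Big(\frac{G^{-1}-G}{2},\ \frac{G^{-1}+G}{2i},\ 1\Big)dz. \tag{2.1}$$

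These data live on a hyperelliptic curve of genus $n$. They are regular except for one Enneper end at $z=\infty$, and $G$ has degree $n+1$.

The zeros and poles of $G^2$ interlace, so $G^2$ maps $\mathbb H$ into itself. On $\overline{\mathbb H}$ we take the branch $G=e^{\lambda+i\theta}$ with $0\le\theta\le\pi/2$. Then $\theta=\pi/2$ on $A$ and $\theta=0$ on $B$. Writing $X=(u,v,x)$, we have

$$(u_x,v_x)=\sinh\lambda\,(-\cos\theta,\sin\theta),\qquad (u_y,v_y)=\cosh\lambda\,(\sin\theta,\cos\theta). \tag{2.2}$$

The conformal factor is $\Lambda=\cosh\lambda$.

The lifts of the intervals $[t_{j-1},t_j]$ generate the homology of the curve. The period along such a lift is twice the increment of $(u,v,0)$ over the interval. So the periods vanish exactly when $(u,v)$ takes the same value at all vertices. Taking this value to be zero, we get

$$u=v_y=0\ \text{ on }A,\qquad v=u_y=0\ \text{ on }B. \tag{2.3}$$

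The surface is then the union of the four quarters $(\pm u,\pm v,x)$.

**Definition 2.1.1.** A *Chen–Gackstatter surface* is given by data (2.1) satisfying (2.3). It is *normalized* if $G^2=2z+O(1/z)$ at infinity. Its *zigzag* is the image of $\mathbb R$ under $\int G\,dz$.

The normalization is achieved by an affine change of $z$. This amounts to a dilation and a vertical translation of the surface.

Henneberg's surface has Gauss map $w$ and height differential $(w-w^{-3})\,dw$, with $w$ identified with $-1/\bar w$. Put $z=\frac12(w^2+w^{-2})$ on the first quadrant of $\{|w|\ge1\}$. Then

$$G_\infty=\sqrt{\tfrac{z-1}2}+\sqrt{\tfrac{z+1}2},\qquad G_\infty^2=2z+O(1/z),$$

and $X_\infty=(u_\infty,v_\infty,x)$, where

$$u_\infty=-\tfrac{\sqrt2}3\operatorname{Re}(z-1)^{3/2},\qquad v_\infty(z)=u_\infty(-\bar z).$$

On the real axis, $u_\infty=0$ for $x\le1$ and $u_\infty<0$ for $x>1$. The normal derivatives there are

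$$\partial_yu_\infty=p(x):=\sqrt{\tfrac12(1-x)_+},\qquad \partial_yv_\infty=q(x):=\sqrt{\tfrac12(1+x)_+}.$$

On $[-1,1]$ we have $p^2+q^2=1$ and $\sigma^2=-p^2\log p^2-q^2\log q^2$.

The reflection $z\mapsto-\bar z$ exchanges the roles of $(u,A,p)$ and $(v,B,q)$. This is what we mean below by "by symmetry". We do not assume that the vertices are symmetric.

### 2.2. Capacity on the circle

Write $D(f)=\int|\nabla f|^2$. Let $K\subset\mathbb R/L\mathbb Z$ be a finite union of closed arcs. We regard $K$ as a subset of the unit circle via $\zeta=e^{2\pi iz/L}$. Let $g_K$ be the Green function of its complement with pole at infinity, and put

$$w_K(z)=\frac L\pi\, g_K(e^{2\pi iz/L})\quad\text{on }(\mathbb R/L\mathbb Z)\times[0,\infty).$$

This function is nonnegative and harmonic, and it vanishes on $K$. The identity $g_K(\zeta)-g_K(1/\bar\zeta)=\log|\zeta|$ shows that $\partial_yw_K=-1$ on the rest of the boundary, and that $g_K(0)=-\log\operatorname{cap}K$. Hence

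$$D(w_K)=\int w_K(x,0)\,dx=\frac{L^2}\pi\log\frac1{\operatorname{cap}K}. \tag{2.4}$$

A single arc occupying the fraction $a$ of the circle has capacity $\sin(\pi a/2)$.

**Theorem 2.2.1** (Haliste [Hal]). *If a union $K$ of at most $k$ closed arcs occupies the fraction $a$ of the unit circle, then $\operatorname{cap}K\le(\sin\frac{\pi a}2)^{1/k}$.*

### 2.3. A plan of the argument

*Step 1. Compare with Henneberg's surface.* We show that $u\ge u_\infty$ and $v\ge v_\infty$. This confines the vertices to $(-1,1)$ and gives compactness (§3).

*Step 2. Blow up near a shortest edge.* This rules out every limit other than $X_\infty$ (§4).

*Step 3. Minimize the height.* We show that the minimum lies in the interior of the simplex of vertices and solves the period problem (§5).

*Step 4. Estimate the minimum.* Piecewise periodic vertices give an upper bound. Theorem 2.2.1 gives a matching lower bound on each subinterval, and the case of equality determines the density (§6).

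## 3. The geometry of a quarter

In this section $X=(u,v,x)$ is a quarter of a normalized Chen–Gackstatter surface. We put $\varphi=u-u_\infty$ and $\psi=v-v_\infty$.

### 3.1. Comparison

**Lemma 3.1.1.** *The functions $\varphi,\psi$ are nonnegative, have finite Dirichlet integrals, and attain their maxima on $[-1,1]$. There are points $s',s$ with $-1\le s'<t_0$ and $t_{2n}<s\le1$ such that*

$$p(s')+\varphi_y(s')=1,\qquad q(s)+\psi_y(s)=1,\qquad \varphi(s')=\psi(s)=0. \tag{3.1}$$

*Proof.* By the normalization, $\nabla\varphi=O(|z|^{-3/2})$ at infinity. At the vertices the gradient has singularities of order $-1/2$. So $D(\varphi)<\infty$. Since $\varphi$ vanishes far out on the negative axis, it tends to $0$ at infinity.

On $\bar A$ we have $\varphi=-u_\infty\ge0$. On $B$ we have $\varphi_y=-p\le0$, which excludes a negative minimum there by Hopf's lemma. Thus $\varphi\ge0$, and $\psi\ge0$ by symmetry.

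On $(t_{2n},\infty)$ the function $G$ runs from $0$ to $\infty$. Choose $s$ there with $G(s)=1$, so that $v_y(s)=1$ by (2.2). If $s>1$, then $\psi(s)=0$, so $\psi_y(s)\ge0$ and $1\ge q(s)>1$. Hence $s\le1$. The point $s'$ is found by symmetry, and (3.1) follows.

Finally, $\varphi=0$ on $(-\infty,-1)$ and $\varphi_y=0$ on $(1,\infty)$. So its maximum is attained on $[-1,1]$, and likewise for $\psi$. ∎

### 3.2. Two estimates

**Lemma 3.2.1.** *For $a\in\mathbb R$, $r>0$ and $z=x+iy\in\mathbb H$,*

$$\Lambda(a+rz)\le\Lambda(a+ir)\sqrt{(1+|z|^2)/y}.$$

*Moreover, $\Lambda(i)$ is bounded by an absolute constant.*

*Proof.* The function $\log|w|$ is 1-Lipschitz for the hyperbolic metric of $\mathbb H$. By the Schwarz–Pick lemma, so is $2\lambda=\log|G^2|$. The hyperbolic distance from $i$ to $z$ is at most $\log((1+|z|^2)/y)$. This proves the inequality.

Next, $2\lambda(i)=\log2+\sum(-1)^j\log|i-t_j|$. This is bounded because $\log|i-t|$ has bounded variation on $[-1,1]$. ∎

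A gradient bound $Cy^{-1/2}$ gives a Hölder bound of exponent $1/2$ up to the real axis. So the normalized quarters of all genera are equicontinuous on bounded subsets of $\overline{\mathbb H}$.

For a vertex $a$, put $Y(z)=X(a+z)-X(a)$ and

$$P(r)=\int_0^\pi|Y(re^{i\vartheta})|^2d\vartheta,\qquad N(r)=\frac{rP'(r)}{2P(r)}.$$

**Lemma 3.2.2.** *The function $N$ increases from $1/2$ to $3/2$, and for almost every $r$,*

$$rN'(r)=\frac2{P(r)}\int_0^\pi|rY_r-N(r)Y|^2d\vartheta. \tag{3.2}$$

*Proof.* By (2.3), $Y\cdot Y_y=0$ on the real axis. Green's formula therefore gives $rP'=2\int_{\mathbb H\cap\{|z|<r\}}|\nabla Y|^2$. By conformality, $r(rP')'=4\int_0^\pi|rY_r|^2d\vartheta$, which yields (3.2). The two limits follow because $P$ is comparable to $r$ near $0$ and to $r^3$ near infinity. ∎

## 4. The limit surface

*Proof of Theorem A.* By §3.2, any subsequence of $(X_n)$ has a further subsequence converging uniformly on bounded sets. Its limit is a conformal harmonic map $(u_\infty+\varphi,v_\infty+\psi,x)$ with $\varphi,\psi\ge0$. We claim that $\varphi=\psi=0$, and we suppose the contrary.

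*Step 1. Linear growth.* Neither $\varphi$ nor $\psi$ vanishes identically. Indeed, if $\psi=0$, then conformality gives $\nabla(u_\infty+\varphi)=\pm\nabla u_\infty$. The sign is $+$ because $u_y\ge0$ in (2.2). So $\varphi$ is constant, and hence zero.

Harnack's inequality in $\mathbb H$ now gives $c>0$ such that, for large $n$,

$$\varphi_n\ge2cy,\qquad\psi_n\ge2cy\qquad\text{on }\{|z|\le2\}.$$

By (3.1), $p(s'_n)\le1-2c$ and $q(s_n)\le1-2c$. Thus all vertices lie in a fixed compact subset of $(-1,1)$.

Let $a_n$ and $a_n+d_n$ be two closest vertices of $X_n$, so that $d_n\le1/n$. We may assume $a_n\to a\in(-1,1)$. On a fixed neighborhood of $a$ we then have

$$u_n\ge(p(a)+c)\,y,\qquad v_n\ge(q(a)+c)\,y. \tag{4.1}$$

*Step 2. Homogeneous limits.* Form $Y_n$ and $N_n$ at the vertex $a_n$. Call a sequence $r_n\to0$ *steady of degree $\gamma$* if $N_n(Rr_n)\to\gamma$ for every $R>0$.

Steady sequences exist after passing to a subsequence. To see this, note that $[\log d_n,\frac12\log d_n]$ has length $\ell_n\to\infty$. Cut it into $\lfloor\sqrt{\ell_n}\rfloor$ equal pieces. On one of them $N_n$ varies by at most $1/\lfloor\sqrt{\ell_n}\rfloor$, and we take $\log r_n$ to be its midpoint. This gives a steady sequence with $r_n\ge d_n$ and $\gamma\ge1/2$.

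For any steady sequence, consider the maps

$$z\mapsto\frac{Y_n(r_nz)}{r_n\Lambda_n(a_n+ir_n)}.$$

They vanish at $0$ and have conformal factor $1$ at $i$. By Lemma 3.2.1, a subsequence converges locally uniformly on $\overline{\mathbb H}$ to a nonconstant conformal harmonic map

$$\tilde Y=(\tilde u,\tilde v,\tau x),\qquad\tau=\lim1/\Lambda_n(a_n+ir_n)\in[0,1].$$

Integrating (3.2) between $r_n/R$ and $Rr_n$ gives $r\tilde Y_r=\gamma\tilde Y$. So $\tilde Y$ is homogeneous of degree $\gamma$. By (4.1),

$$\tilde u\ge\tau(p(a)+c)\,y,\qquad\tilde v\ge\tau(q(a)+c)\,y. \tag{4.2}$$

*Step 3. The degree is $1/2$.* By conformality, $\tilde u$ and $\tilde v$ are not both zero. A positive homogeneous harmonic function on $\mathbb H$ has degree at most $1$, so $\gamma\le1$.

Suppose $\gamma=1$. Then $\tilde u=\alpha y$ and $\tilde v=\beta y$, and conformality gives $\alpha^2+\beta^2=\tau^2>0$. This contradicts (4.2), since $p(a)^2+q(a)^2=1$.

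Hence $\gamma<1$, and homogeneity forces $\tau=0$. Then $\tilde u+i\tilde v$ or its conjugate equals $Cz^\gamma$ with $C\ne0$. Its image is a sector of angle $\gamma\pi$ contained in a quadrant. Therefore $\gamma=1/2$ and

$$\tilde u^2+\tilde v^2=|C|^2|z|. \tag{4.3}$$

*Step 4. The contradiction.* For the sequence constructed in Step 2, we now have

$$\tfrac12\le N_n(Rd_n)\le N_n(Rr_n)\to\tfrac12 .$$

So $(d_n)$ is itself steady, and (4.3) holds for its limit map. But $u_n=v_n=0$ at the vertex $a_n+d_n$, so that limit has $\tilde u(1)=\tilde v(1)=0$. This contradiction proves the claim.

It follows that $X_n\to X_\infty$ uniformly on bounded sets. By Lemma 3.1.1 the convergence is uniform on $\overline{\mathbb H}$. By Schwarz reflection it is smooth off $[-1,1]$. This proves (i).

In particular, $G_n\to G_\infty$ in $\mathbb H$. Lemma 3.2.1 then gives locally uniform convergence of $\int_i^zG_n\,dz$ on $\overline{\mathbb H}$. On $[-1,1]$ we have $G_\infty=q+ip$, with primitive $\frac43(q^3-ip^3)$, which traces the stated arc. For $x>1$ the function $G_\infty$ is real, and for $x<-1$ it is imaginary. These two intervals give the rays, and (ii) follows. ∎

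## 5. The height function

### 5.1. Definition

Let $\overline\Delta_n=\{-1\le t_0\le\dots\le t_{2n}\le1\}$, and define $A$ and $B$ as before. Deleting a pair of equal entries changes these sets only in finitely many points. Thus we may regard $\overline\Delta_m$ as part of $\overline\Delta_n$ for $m<n$.

Let $\mathcal D_A$ be the Hilbert space of functions on $\mathbb H$ with finite Dirichlet integral whose trace vanishes almost everywhere on $A$. Define $\mathcal D_B$ likewise. Since $A\supset(-\infty,-1)$ and $B\supset(1,\infty)$, the trace inequality

$$\|f\|_{L^4[-1,1]}\le C\,D(f)^{1/2} \tag{5.1}$$

holds on both spaces, with an absolute constant.

**Definition 5.1.1.** The *height* of $t\in\overline\Delta_n$ is

$$\mathcal H(t)=\max_{\varphi\in\mathcal D_A}\Big(2\int_{-1}^1p\varphi\,dx-D(\varphi)\Big)+\max_{\psi\in\mathcal D_B}\Big(2\int_{-1}^1q\psi\,dx-D(\psi)\Big).$$

From now on $\varphi,\psi$ denote the unique maximizers. They are nonnegative, since taking absolute values does not decrease either functional. We have

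$$\int\nabla\varphi\cdot\nabla f=\int_{-1}^1pf\,dx\qquad(f\in\mathcal D_A), \tag{5.2}$$

and similarly for $\psi$. Consequently $\mathcal H(t)=D(\varphi)+D(\psi)$, and the harmonic functions $u=u_\infty+\varphi$ and $v=v_\infty+\psi$ satisfy (2.3).

If $t$ comes from a normalized Chen–Gackstatter surface, then the functions of Lemma 3.1.1 satisfy these Euler equations. In that case $\mathcal H(t)=D(X-X_\infty)$.

We need the local form of $u$ at a vertex $t_j$ separating $A$ from $B$. Reflection in the coordinate $\sqrt{z-t_j}$ gives a convergent expansion

$$u=2\kappa_jr^{1/2}\sin\frac\vartheta2+\sum_{k\ge1}c_kr^{k+1/2}\sin\big((k+\tfrac12)\vartheta\big), \tag{5.3}$$

where $r=|z-t_j|$ and the angle $\vartheta$ is measured from $A$. Let $\kappa'_j$ be the corresponding coefficient of $v$, with the angle measured from $B$. The same reflection at infinity shows that $\varphi,\psi=O(|z|^{-1/2})$, with gradients $O(|z|^{-3/2})$. In particular, $\varphi$ and $\psi$ are bounded.

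We also need to compare two configurations. Suppose $A\subset\hat A$, with corresponding functions $\hat\varphi$ and $\hat u$. Then (5.2) and Green's formula give

$$D(\varphi)-D(\hat\varphi)=D(\varphi-\hat\varphi)=\int_{\hat A\setminus A}u\,\hat u_y\,dx. \tag{5.4}$$

The analogous identity holds for $\psi$.

### 5.2. Adding a handle

**Lemma 5.2.1.** *The height attains its minimum on $\overline\Delta_n$, and every minimizer has distinct entries.*

*Proof.* Let $t^k\to t$. Multiply the bounded maximizers for $t$ by logarithmic cutoffs vanishing near the vertices of $t$. This changes the functionals by as little as we please, and the products are admissible for $t^k$ when $k$ is large. So $\mathcal H$ is lower semicontinuous and has a minimum.

Suppose that $t$ has a repeated entry, so that it represents a point of $\overline\Delta_{n-1}$. Choose $x_0\in(-1,1)$ which is not a vertex. By symmetry we may assume $x_0\in B$. Since $\varphi\ge0$ and $\varphi_y(x_0)=-p(x_0)<0$, we have $\varphi(x_0)>0$.

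Move the interval $I=(x_0-\varepsilon,x_0+\varepsilon)$ from $B$ to $A$. This produces a point $\hat t\in\overline\Delta_n$.

On $I$ the function $\varphi-\hat\varphi=\varphi$ is bounded below by a positive constant. By (5.1) and (5.4),

$$D(\varphi)-D(\hat\varphi)\ge c\,\varepsilon^{1/2}.$$

Also on $I$, we have $\hat v=\hat\psi-\psi$, and $v_y$ is bounded. Hence

$$D(\hat\psi)-D(\psi)=D(\hat\psi-\psi)=\int_I\hat v\,v_y\,dx\le C\varepsilon^{3/4}D(\hat\psi-\psi)^{1/2}.$$

This difference is therefore $O(\varepsilon^{3/2})$. So $\mathcal H(\hat t)<\mathcal H(t)$ for small $\varepsilon$. ∎

### 5.3. Moving a vertex

Let $n\ge1$, and let $t$ have distinct entries. Then $\varphi$ and $\psi$ are positive in $\mathbb H$.

All $\kappa_j$ and $\kappa'_j$ are positive. Indeed, if $t_j<1$ then $u>0$ near $t_j$, whereas every higher mode in (5.3) changes sign. If $t_j=1$, apply the same reasoning to $\varphi$, using $u_\infty=O(r^{3/2})$. The claim for $\kappa_j'$ follows by symmetry.

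Put $f_1=u_x-iu_y$ and $f_2=v_x-iv_y$. The map $(u,v,x)$ is conformal exactly when $Q=f_1^2+f_2^2+1$ vanishes. By (2.3), $Q$ is real on the real axis. It has at most simple poles at the vertices, and it is $O(1/z)$ at infinity because $X_\infty$ is conformal. Thus, by (5.3),

$$Q=\sum_j\frac{b_j}{z-t_j},\qquad b_j=(-1)^j(\kappa_j^2-\kappa_j'^2).$$

**Lemma 5.3.1.** *We have $\partial\mathcal H/\partial t_j=-\pi b_j$. The derivative is one-sided if $t_j=\pm1$.*

*Proof.* This is the Griffith–Irwin computation from fracture mechanics. Take two configurations which differ only in that $t_j$ is displaced by $\varepsilon$. Label them so that $A\subset\hat A$.

The expansions (5.3) hold on half-disks of a fixed radius, with bounds independent of $\varepsilon$, because the Dirichlet integrals are bounded. So (5.4) gives

$$D(\varphi)-D(\hat\varphi)=\int_0^\varepsilon\frac{2\kappa_j\hat\kappa_j\sqrt r}{\sqrt{\varepsilon-r}}\,dr+O(\varepsilon^2)=\pi\kappa_j\hat\kappa_j\,\varepsilon+O(\varepsilon^2).$$

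In particular $D(\varphi-\hat\varphi)\to0$, whence $\hat\kappa_j-\kappa_j\to0$. So enlarging $A$ at $t_j$ lowers $D(\varphi)$ at the rate $\pi\kappa_j^2$. By symmetry, it raises $D(\psi)$ at the rate $\pi\kappa_j'^2$. Increasing $t_j$ enlarges $A$ exactly when $j$ is even, which gives the formula. ∎

### 5.4. The period problem

**Theorem 5.4.1.** *For $n\ge1$, every minimizer of $\mathcal H$ on $\overline\Delta_n$ defines a normalized Chen–Gackstatter surface of genus $n$, with quarter $(u,v,x)$.*

*Proof.* By Lemmas 5.2.1 and 5.3.1,

$$Q=\frac{b_0}{z-t_0}+\frac{b_{2n}}{z-t_{2n}},\qquad b_0\le0\le b_{2n}.$$

Here $b_0=0$ unless $t_0=-1$, and $b_{2n}=0$ unless $t_{2n}=1$.

Suppose $t_{2n}=1$. Along $[1,\infty)$, the function $u$ starts at $0$, is then positive, and tends to $-\infty$. At a maximum point $s>1$ we have $u_x=u_y=v_x=0$. Since $\psi\geq0$ vanishes at $s$, we also have $v_y(s)\ge q(s)>1$. Hence $Q(s)=1-v_y(s)^2<0$. As $s-t_0>s-1$, this forces $|b_0|>b_{2n}$.

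By symmetry, $t_0=-1$ forces $b_{2n}>|b_0|$. So each of the conditions $t_{2n}=1$ and $t_0=-1$ implies the other, and together they are contradictory. Thus neither holds, and $Q=0$.

Now put $G=-f_1+if_2$. Then $G^{-1}=f_1+if_2$, and $(u,v,x)$ is given by the integral in (2.1). By (2.3), $G^2$ is real on the real axis. It therefore extends by reflection, without zeros or poles away from the vertices. Moreover, $G^2=2z+O(1/z)$ at infinity.

On $B$ we have $G=v_y-u_x$ and $G^{-1}=v_y+u_x$. Since $\kappa_j,\kappa_j'>0$, the expansion (5.3) shows that $G^2$ has a simple zero at $t_j$ for even $j$ and a simple pole for odd $j$. So $G^2$ is the product in (2.1), with $\rho=2$. The periods vanish by (2.3). ∎

This proves the first assertion of Theorem B and shows that $\mathcal H_n=\min_{\overline\Delta_n}\mathcal H$.

## 6. The distribution of the handles

### 6.1. The upper bound

**Lemma 6.1.1.** $\limsup n\mathcal H_n\le S^2/2\pi$.

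*Proof.* Divide $[-1,1]$ into intervals $W_i$ of equal length $L$. Let $p_i,q_i,\sigma_i$ be the values of $p,q,\sigma$ at their midpoints, and define $a_i\in(0,1)$ by $\sin(\pi a_i/2)=p_i$.

Divide $W_i$ into $n_i$ equal cells, where $\sum n_i=n$. Assign the middle fraction $1-a_i$ of each cell to $B$ and the rest to $A$. This defines $t\in\overline\Delta_n$ with $t_{2n}=1$.

Consider the vertical half-strip over one cell, and let $K$ be the closure of the part of the cell in $A$. The periodic function $w_K$ of §2.2 is even about both walls of the strip, so its normal derivative vanishes there. It therefore maximizes $2\int f\,dx-D(f)$ among all functions on the strip which vanish on $K$.

On $W_i$ we have $p^2\le p_i^2+L/4$. Since $\varphi\ge0$, (2.4) shows that the strip contributes at most

$$\Big(p_i^2+\frac L4\Big)\frac{L^2}{\pi n_i^2}\log\frac1{p_i}$$

to $2\int p\varphi-D(\varphi)$. The region $|x|>1$ contributes a nonpositive amount. The same bounds hold for $\psi$, with $q_i$ in place of $p_i$.

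Since $p_i^2,q_i^2\ge L/4$, we obtain

$$\mathcal H_n\le\sum_i\frac{L^2(\sigma_i^2+\eta)}{2\pi n_i},\qquad\eta=\frac L2\log\frac4L.$$

Choose $n_i$ asymptotically proportional to $\sqrt{\sigma_i^2+\eta}$. Then

$$\limsup2\pi n\mathcal H_n\le\Big(\sum_iL\sqrt{\sigma_i^2+\eta}\Big)^2 ,$$

and the right side tends to $S^2$ as $L\to0$. ∎

### 6.2. The lower bound

Fix a minimizer in each genus, with functions $\varphi_n,\psi_n$ and measure $\mu_n$. Let $\varphi_n^*,\psi_n^*$ be the harmonic conjugates with mean zero on $\Omega=(-1,1)\times(0,1)$. Then $\partial_x\varphi_n^*=p$ on $B$ and $\partial_x\psi_n^*=q$ on $A$.

**Lemma 6.2.1.** *The functions $\sqrt n\,\varphi_n^*$ and $\sqrt n\,\psi_n^*$ tend to zero in $L^2(\Omega)$.*

*Proof.* By (5.2) and Lemma 6.1.1, $\int p\varphi_n=D(\varphi_n)=O(1/n)$. So $\sqrt n\,\varphi_n$ is bounded in the Dirichlet norm. Any weak limit $f$ satisfies $f\ge0$ and $\int_{-1}^1pf=0$, and therefore vanishes on $(-\infty,1)$.

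Hence $f$ is admissible in (5.2) for every $n$, and $\int\nabla\varphi_n\cdot\nabla f=0$. Passing to the limit gives $f=0$.

It follows that $\sqrt n\,\nabla\varphi_n^*$ tends weakly to zero, and Rellich's theorem applies. The case of $\psi_n^*$ follows by symmetry. ∎

For an open interval $V\subset(-1,1)$, let $E_n(V)$ be the Dirichlet integral of $(\varphi_n,\psi_n)$ over $V\times(0,\infty)$.

**Lemma 6.2.2.** $\displaystyle\liminf_{n\to\infty}\ 2\pi n\,E_n(V)\,\mu_n(V)\ge\Big(\int_V\sigma\Big)^2.$

*Proof.* First consider an open interval $W\subset(-1,1)$ of length $L$, containing $\nu_n$ vertices. Let $p_W,q_W$ be the infima of $p,q$ on $W$, so that $p_W^2+q_W^2=1-L/2$.

Fix $\delta\in(0,1)$, and let $W'$ be the concentric open interval of length $(1-\delta)L$. Choose a smooth function $\chi$ with $0\le\chi\le1$, compactly supported in $W\times[0,1)$ and equal to $1$ on $W'\times\{0\}$. By Lemma 6.2.1,

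$$D(\chi\varphi_n^*)+D(\chi\psi_n^*)\le E_n(W)+o(1/n). \tag{6.1}$$

Identify the endpoints of $W$ to form a circle. Let $K$ and $K'$ be the complements in this circle of $B\cap W'$ and $A\cap W'$. Each consists of at most $\nu_n/2+1$ arcs. The fractions $a,a'$ of the circle which they occupy satisfy $a+a'=1+\delta$.

The function $w_K$ is nonnegative and vanishes on $K$. On the rest of the circle, $\partial_x(\chi\varphi_n^*)=p$. So (2.4) and Stokes' theorem give

$$p_W\,D(w_K)\le\int w_K\,\partial_x(\chi\varphi_n^*)\,dx=\int dw_K\wedge d(\chi\varphi_n^*)\le D(w_K)^{1/2}D(\chi\varphi_n^*)^{1/2}.$$

Hence $D(\chi\varphi_n^*)\ge p_W^2D(w_K)$, and similarly $D(\chi\psi_n^*)\ge q_W^2D(w_{K'})$.

Put $\alpha=\sin^2(\pi a/2)$ and $\alpha'=\sin^2(\pi a'/2)$. By (2.4) and Theorem 2.2.1,

$$D(\chi\varphi_n^*)+D(\chi\psi_n^*)\ge\frac{L^2}{\pi(\nu_n+2)}\big(-p_W^2\log\alpha-q_W^2\log\alpha'\big). \tag{6.2}$$

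We have $\alpha+\alpha'\le1+\pi\delta/2$. Using $s\log(s/\alpha)\ge s-\alpha$, we see that the bracket in (6.2) is at least $e(W)-\pi\delta/2$, where

$$e(W)=-p_W^2\log p_W^2-q_W^2\log q_W^2-L/2.$$

Combine (6.1) with (6.2), use $\nu_n=(2n+1)\mu_n(W)$, and let $n\to\infty$ and then $\delta\to0$. This gives

$$\liminf2\pi nE_n(W)\mu_n(W)\ge L^2e(W)_+.$$

Now subdivide $V$ into intervals $W_i$. By the Cauchy–Schwarz inequality,

$$\liminf\sqrt{2\pi nE_n(V)\mu_n(V)}\ge\sum_i|W_i|\sqrt{e(W_i)_+}.$$

As the mesh tends to zero, $e(W_i)-\sigma^2$ tends to zero uniformly on $W_i$. So the right side tends to $\int_V\sigma$. ∎

### 6.3. The density

*Conclusion of the proof of Theorem B.* Lemma 6.1.1, together with Lemma 6.2.2 for $V=(-1,1)$, gives $n\mathcal H_n\to S^2/2\pi$.

For the uniform estimate, extend $\varphi_n$ evenly across the real axis. Then $\varphi_n+|y|$ is subharmonic, because $\partial_y\varphi_n\ge0$ on $A$ and $\partial_y\varphi_n=-p\ge-1$ on $B$.

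Fix $x_0\in[-1,1]$, and let $m(r)$ be the mean of $\varphi_n$ over the circle of radius $r$ about $x_0$. The trace and Cauchy–Schwarz inequalities give

$$m(1)\le C\sqrt{D(\varphi_n)},\qquad |m(r)-m(1)|\le C\sqrt{D(\varphi_n)\log(1/r)}\quad(r<1).$$

Therefore

$$\varphi_n(x_0)\le m(1/n)+1/n=O\big(\sqrt{(\log n)/n}\,\big).$$

By Lemma 3.1.1 this bounds $\varphi_n$ everywhere. The same holds for $\psi_n$, and (i) is proved.

For (ii), fix $c\in(-1,1)$. Put $V_-=(-1,c)$, $V_+=(c,1)$ and $S_\pm=\int_{V_\pm}\sigma$. Consider any subsequence along which $\mu_n(V_\pm)\to m_\pm$ and $2\pi nE_n(V_\pm)\to e_\pm$. Then

$$m_-+m_+\le1,\qquad e_-+e_+\le S^2,\qquad \sqrt{m_\pm e_\pm}\ge S_\pm .$$

It follows that

$$S=S_-+S_+\le\sqrt{m_-e_-}+\sqrt{m_+e_+}\le\sqrt{(m_-+m_+)(e_-+e_+)}\le S.$$

Equality holds throughout. Hence $e_\pm=S^2m_\pm$ and $m_\pm=S_\pm/S$. So $\mu_n((-1,c))\to S^{-1}\int_{-1}^c\sigma$ for every $c$, which is (ii). ∎
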